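\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{hyperref}

\title[Discontinuity of the Brown measure and large deviations]
{Discontinuity of the Brown measure and large deviations for eigenvalues of
non--Hermitian matrices: analytic discs and surgery on the Schur form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Brown measure, non-Hermitian random matrices, large deviations,
free entropy, balayage}
\subjclass{60B20 (Primary), 46L54, 60F10, 31A15 (Secondary)}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\A}{\mathfrak{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
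\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\st}{^{\star}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Van}{Van}

\begin{document}

\begin{abstract}
When matrices converge in $\star$--moments to an operator $x$, their eigenvalues
need not follow the Brown measure $\mu_x$. We determine all the ways in which
this can fail, and the probability of each. A compactly supported probability
measure $\nu$ is a possible limit of the eigenvalue distributions if and only if
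its logarithmic potential nowhere exceeds that of $\mu_x$. If $x$ has finite
free entropy, the matrices with eigenvalue distribution close to such a $\nu$
form a fraction $\exp\big(-N^2(\Sigma(\mu_x)-\Sigma(\nu)+o(1))\big)$ of the
microstates of $x$, where $\Sigma(\nu)=\iint\log|z-w|\,d\nu\,d\nu$. More
generally, for every matrix model with a norm cutoff and a continuous, not
necessarily convex, potential, the large deviations of the complex eigenvalues
are obtained from those of the $\star$--moments by adding this universal term.
The proofs combine Hermitian reduction, Poletsky's analytic discs and a surgery
on the diagonal blocks of the Schur form.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Eigenvalues and $\star$--moments}
Free probability describes a large non--Hermitian matrix through its
$\star$--moments. These define a limit operator $x$, and the Brown measure
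$\mu_x$ \cite{Brown} is the prediction for the eigenvalues. Belinschi, \'Sniady
and Speicher \cite{BSS} showed how to compute $\mu_x$ for polynomials in free
variables, and conjectured that the prediction is correct for polynomials in
Wigner matrices. After work on Ginibre matrices \cite{CGH,Han1}, the conjecture
was proved for GUE matrices by Collins, Kitagawa, Miyagawa, Yuan and Zhong
\cite{CKMYZ}, and under density and moment assumptions by Han \cite{Han2}.

\subsection{Discontinuity of the Brown measure}
The conjecture is one instance of a general problem. The prediction is sometimes
wrong: nilpotent Jordan blocks converge to a Haar unitary. Biane and Lehner
\cite{BL} observed that the true limit and the Brown measure are always related
by balayage. Haagerup \cite{Haa} and \'Sniady \cite{Sn02} proved that a small
random perturbation restores the prediction; see also \cite{GWZ}. \'Sniady
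\cite{Sn03} deduced that the free entropy of $x$ does not change if one keeps
only the microstates with the predicted eigenvalue distribution. In
\cite[Section 7]{BSS} the authors point to growing evidence that the exceptions
are very rare. We ask two questions. Which wrong limits are possible for a
given $x$? And exactly how rare is each of them?

\subsection{Large deviations}
The second question belongs to the theory of large deviations at speed $N^2$.
For the Ginibre and elliptic ensembles this theory is due to Ben Arous and
Zeitouni \cite{BZ} and to Petz and Hiai \cite{PH}. Their proofs, like all the
extensions to complex eigenvalues that we know of, start from an explicit joint
density of the eigenvalues. No such density is available for a general weight
$\exp(-N^2\tr v(X,X\st))$. We shall see that none is needed: once the
$\star$--moments are fixed, the remaining fluctuations of the eigenvalues do not
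depend on the model.

\subsection{The main tools: $\mathbf{(i)}$ analytic discs}
Let $f$ be holomorphic near the closed unit disc and let $J$ be a large
nilpotent Jordan block. Then $f(J)$ has the single eigenvalue $f(0)$, while its
limit is normal and is distributed as the boundary values of $f$. By the theory
of Poletsky \cite{Pol} and of Bu and Schachermayer \cite{BS}, every balayage is
approximately a mixture of such moves. To perform them with a small change in
operator norm we use slowly varying weighted shifts, in the tradition of
\cite{Berg} and of the work on norm limits of nilpotents \cite{Her,AFV}.

\subsection{The main tools: $\mathbf{(ii)}$ surgery on the Schur form}
The eigenvalues of a triangular matrix are determined by a thin strip of
diagonal blocks, while almost all of its degrees of freedom lie outside this
strip. (This was exploited for free entropy dimension in \cite{DJS}.) We use it
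twice. First, we show that after a small perturbation and a random ordering of
the eigenvalues, most blocks are almost normal. Analytic discs can therefore be
inserted into an arbitrary matrix. Second, replacing the blocks changes volumes,
on the scale $e^{N^2}$, only through the Vandermonde determinant.

\subsection{Overview of this article and statement of results}
Write $L_\nu(z)=\int\log|z-w|\,d\nu(w)$ and $\Sigma(\nu)=\int L_\nu\,d\nu$, and
let $\nu\prec\mu$ mean that $L_\nu\le L_\mu$ on $\C$. Both answers are contained
in the function
\begin{equation}\label{eq:cost}
\cC(\nu|\mu)=\begin{cases}
\Sigma(\mu)-\Sigma(\nu)&\text{if }\nu\prec\mu\text{ and }\Sigma(\nu)>-\infty,\\
+\infty&\text{otherwise,}\end{cases}
\end{equation}
and in the order $\prec$ that appears in it.

Section \ref{sec:prelim} collects the background. Section \ref{sec:blocks}
constructs the almost normal blocks and the matrices which will replace them.

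In Section \ref{sec:limits} we prove that the possible limits of the eigenvalue
distributions are exactly the measures $\nu\prec\mu_x$ (Theorem
\ref{thm:limits}). Each of them is reached by a vanishing perturbation of any
given approximating sequence. If $L_\nu=L_{\mu_x}$ off the spectrum of $x$, the
perturbation can even vanish in operator norm.

In Section \ref{sec:ld} we prove our main result, Theorem \ref{thm:ldp}. If the
$\star$--distribution $\tau$ of a matrix model has rate function $I(\tau)$, then
jointly with the eigenvalue distribution $\nu$ it has rate function
$$I(\tau)+\cC(\nu|\mu_\tau).$$
Correspondingly, prescribing $\nu$ lowers the free entropy of $x$ by exactly
$\cC(\nu|\mu_x)$ (Theorem \ref{thm:chi}). The case $\nu=\mu_x$ is the theorem of
\cite{Sn03}. A rate function of a related form governs the zeros of Gaussian
polynomials \cite{ZZ}.

Section \ref{sec:final} describes what our results do not cover.

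\section{Preliminaries}\label{sec:prelim}

The letters $\mu,\nu$ denote compactly supported probability measures on $\C$.
We metrize weak convergence by $\dd(\mu,\nu)=\sup|\int f\,d(\mu-\nu)|$, the
supremum being over $1$--Lipschitz $f$ with $|f|\le1$. We write
$\D_R=\{|z|\le R\}$. On $\M_N$ we use the normalized trace $\tr$, the operator
norm $\|\cdot\|$ and the norm $\|A\|_2=(\tr AA\st)^{1/2}$. Volumes refer to
Lebesgue measure on the matrix entries.

\subsection{Brown measure}
Let $\A$ be a von Neumann algebra with a faithful normal tracial state $\phi$.
For $x\in\A$ put
$$\log\Delta_\eta(x)=\tfrac12\phi\big(\log(xx\st+\eta^2)\big),\qquad
\Delta(x)=\lim_{\eta\downarrow0}\Delta_\eta(x).$$
The Brown measure is determined by $L_{\mu_x}(z)=\log\Delta(x-z)$ and is
supported in the spectrum $\sigma(x)$. For a matrix it is the eigenvalue
distribution.

We write $A_N\to x$ if the matrices $A_N$ are uniformly bounded in norm and
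converge to $x$ in $\star$--moments. Only the fact that their sizes tend to
infinity will matter, so our statements apply to subsequences and to blocks.

The Brown measure of a block triangular operator is the weighted sum of the
Brown measures of its diagonal blocks \cite{Brown}. Suppose that $A_N\to x$ is
block triangular, and that its finitely many diagonal blocks converge to
operators $t_j$ and have relative sizes converging to $\theta_j>0$. Taking a
joint limit of $A_N$ and the block projections gives
\begin{equation}\label{eq:additive}
\mu_x=\sum_j\theta_j\,\mu_{t_j}.
\end{equation}

\subsection{Balayage}\label{subsec:balayage}
Let $\nu\prec\mu$ and let $U$ be the unbounded component of
$\C\setminus\supp\mu$. The function $L_\nu-L_\mu\le0$ is subharmonic on
$U\cup\{\infty\}$ and vanishes at $\infty$. Hence $L_\nu=L_\mu$ on $U$, and
$\nu(U)=0$.

We also have
$\Sigma(\nu)\le\int L_\mu\,d\nu=\int L_\nu\,d\mu\le\Sigma(\mu)$. If
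$\Sigma(\nu)>-\infty$, it follows that
$$\Sigma(\mu)-\Sigma(\nu)\ge
-\iint\log|z-w|\,d(\mu-\nu)(z)\,d(\mu-\nu)(w).$$
The right side is positive unless $\mu=\nu$ \cite[Lemma I.1.8]{ST}. Thus
$\cC(\nu|\mu)>0$ for $\nu\ne\mu$.

Finally, the observation of Biane and Lehner reads
\begin{equation}\label{eq:necessary}
A_N\to x,\quad \mu_{A_N}\to\nu\qquad\Longrightarrow\qquad\nu\prec\mu_x.
\end{equation}
Indeed, $L_{\mu_{A_N}}(z)\le\log\Delta_\eta(A_N-z)$. Passing to the limit in the
sense of distributions gives $L_\nu(z)\le\log\Delta_\eta(x-z)$ almost
everywhere. This holds everywhere, since the left side is subharmonic and the
right side is continuous. Now let $\eta\downarrow0$.

\subsection{Mixed orderings}\label{subsec:mixed}
Order a list of $N$ points of $\D_R$ uniformly at random and cut it into a fixed
number of segments whose lengths tend to infinity. By Chebyshev's inequality
there are $\epsilon_N\to0$, independent of the list, such that with positive
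probability the empirical measure of every segment is within $\epsilon_N$ of
that of the whole list. We call such an ordering \emph{mixed}. Recall that the
eigenvalues can be placed on the diagonal of the Schur form in any order.

\section{Almost normal blocks and analytic discs}\label{sec:blocks}

\subsection{Regularization}
We need \'Sniady's regularization \cite{Sn02} together with control of the
eigenvectors. Hermitian reduction gives a short derivation.

Let $G$ be a Ginibre matrix: its entries are independent centered complex
Gaussians of variance $1/N$. Recall that $\E\|G\|\le3$ and
$\Prob(\|G\|\le3)\to1$. For deterministic $A$ and $\delta>0$ put
$$X=A+\delta G,\qquad R_1=(XX\st+\eta^2)^{-1},\qquad R_2=(X\st X+\eta^2)^{-1},$$
and $v=\eta\tr R_1=\eta\tr R_2=\partial_\eta\log\Delta_\eta(X)$. The derivative
of $X\st R_1$ with respect to $\overline{G_{ij}}$ is $\delta\eta^2R_2e_{ji}R_1$.
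Gaussian integration by parts and the Cauchy--Schwarz inequality give
$$\delta\,\E v^2=\E\tr(GX\st R_1)\le(\E\tr R_1)^{1/2}=(\E v/\eta)^{1/2}.$$
Hence $\E v\le\delta^{-2/3}\eta^{-1/3}$. By the Cauchy--Binet formula the
function $\zeta\mapsto\log\Delta_\eta(A+\zeta\delta G)$ is subharmonic. The law
of $G$ is invariant under multiplication by phases, so
$\E\log\Delta_\eta(X)\ge\log\Delta_\eta(A)$. Integrating the bound on $\E v$
over $0<\eta<\delta^2$, we obtain
\begin{equation}\label{eq:reg}
\E\log\Delta(A+\delta G)\ge\log\Delta_{\delta^2}(A)-\tfrac32\delta^{2/3}.
\end{equation}

Now let $A_N\to x$. After scaling, $\|A_N\|\le1$. Put $B_N=A_N+\delta_NG$ and
apply \eqref{eq:reg} to $A_N-z$. If $\delta_N\ge1/N$ tends to zero slowly
enough, then
\begin{equation}\label{eq:mean}
\liminf_N\E\int_{\D_2}L_{\mu_{B_N}}\ge\int_{\D_2}L_{\mu_x},
\end{equation}
where the integrals are with respect to area. Let $1/\kappa_i$ be the distance
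from the $i$-th unit eigenvector of $B_N$ to the span of the others. Thus
$\kappa_i$ is the condition number of the eigenvalue $\lambda_i$. Banks,
Kulkarni, Mukherjee and Srivastava \cite[Theorem 1.5]{BKMS} proved that for
every open $U\subset\C$,
$$\E\sum_{\lambda_i\in U}\kappa_i^2\le
\frac{N^2\operatorname{area}(U)}{\pi\delta_N^2}.$$
So the event that $\|G\|\le3$ and all $\kappa_i\le N^3$ has probability tending
to one. The random integral in \eqref{eq:mean} is at most the uniformly
integrable variable $4\pi\log(3+\|G\|)$. We can therefore pick realizations in
this event for which \eqref{eq:mean} holds without the expectation.

For these realizations, any limit point $\nu$ of $\mu_{B_N}$ is supported in
$\D_1$, satisfies $\nu\prec\mu_x$ by \eqref{eq:necessary}, and has
$\int_{\D_2}L_\nu\ge\int_{\D_2}L_{\mu_x}$. Thus $\nu=\mu_x$. The determinant of
the unit eigenvectors has modulus at least $\prod_i\kappa_i^{-1}$. This proves
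the following.

\begin{lemma}\label{lem:reg}
If $A_N\to x$, there are matrices $B_N$ with $\|B_N-A_N\|\to0$ and
$\mu_{B_N}\to\mu_x$, each having a basis of unit eigenvectors whose determinant
has modulus at least $N^{-3N}$.
\end{lemma}

\begin{remark}
Arguing by contradiction, we get a uniform version. Fix $R$, $\epsilon>0$ and a
neighborhood $\cU$ of $\mu_x$. Suppose that $\|A\|\le R$, that the size of $A$
is large enough, and that sufficiently many $\star$--moments of $A$ are
sufficiently close to those of $x$. Then there is $B$ with
$\|B-A\|\le\epsilon$, $\mu_B\in\cU$ and the same bound on the eigenvectors.
\end{remark}

\subsection{Random ordering of the eigenvalues}
We show next that even a weak bound of this kind makes most diagonal blocks of
the Schur form almost normal. Let $B_N$ be bounded, with a basis of unit
eigenvectors whose determinant has modulus $e^{-o(N^2)}$. List these vectors in
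a uniformly random order $v_1,\dots,v_N$. The Gram--Schmidt procedure gives an
orthonormal basis in which $B_N$ is upper triangular. We call this the
\emph{random Schur form}. Put
$$V_k=\operatorname{span}(v_1,\dots,v_k),\qquad
d_k=-\E\log\dist(v_{k+1},V_k).$$
By exchangeability, $d_k=-\E\log\dist(v_j,V_k)$ for every $j>k$. Hence
$0=d_0\le d_1\le\dots\le d_{N-1}$. Since $\sum_kd_k=o(N^2)$, we have
$d_{\lfloor(1-\theta)N\rfloor}=o(N)$ for each fixed $\theta\in(0,1)$.

Fix $b$ and consider the diagonal block in positions $k+1,\dots,k+b$. It equals
$M_k\Lambda_kM_k^{-1}$, where $\Lambda_k$ is its diagonal and the columns of
$M_k$ are the normalized projections of $v_{k+1},\dots,v_{k+b}$ onto
$V_k^\perp$. The matrix $M_k$ is upper triangular, with unit columns and
positive diagonal. Therefore it is close to the identity as soon as its
determinant is close to $1$. Moreover $\det M_k\le1$ and
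$$-\E\log\det M_k=\sum_{j=0}^{b-1}(d_{k+j}-d_k)\le b\,(d_{k+b}-d_k).$$
Summed over the multiples $k$ of $b$ with $k+b\le(1-\theta)N$, the right side
telescopes to $o(N)$. Applying Markov's inequality and letting
$\theta\downarrow0$, we arrive at the next lemma.

\begin{lemma}\label{lem:normal}
Let $B_N$ be as above, fix $b$ and $\epsilon>0$, and cut the diagonal of the
random Schur form into consecutive $b\times b$ blocks. The expected number of
blocks whose strictly upper triangular part has norm greater than $\epsilon$ is
$o(N)$.
\end{lemma}

\subsection{Analytic discs}
Let $K\supset\supp\mu$ be compact. Assume that $\nu\prec\mu$ and that
$L_\nu=L_\mu$ off $K$; then also $\supp\nu\subset K$. Let $\Omega\supset K$ be
open and bounded. We want a matrix with eigenvalue distribution near $\nu$ which
is close to a normal matrix with eigenvalue distribution near $\mu$.

The function $g=L_\mu-L_\nu\ge0$ is integrable and vanishes off $K$. If $w$ is
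smooth and subharmonic near $K$, then
$\int w\,d(\mu-\nu)=\frac1{2\pi}\int g\,\nabla^2w\ge0$. By mollification,
\begin{equation}\label{eq:jensen}
\int w\,d\nu\le\int w\,d\mu\quad
\text{for every bounded subharmonic $w$ on $\Omega$}.
\end{equation}

A \emph{disc} is a function $f$ holomorphic near $\D_1$ with
$f(\D_1)\subset\Omega$. Let $\omega_f$ be the image under $f$ of the uniform
measure on the unit circle. Poletsky's theorem \cite{Pol} (see also \cite{BS})
says that for $\varphi$ bounded and continuous on $\Omega$, the function
$$w(z)=\inf\Big\{\int\varphi\,d\omega_f:\ f\text{ a disc},\ f(0)=z\Big\}$$
is subharmonic on $\Omega$.

It follows that $(\nu,\mu)$ lies in the weakly closed convex hull of the pairs
$(\delta_{f(0)},\omega_f)$. Otherwise the Hahn--Banach theorem would give real
$\varphi,\psi\in C(\overline\Omega)$ with $\psi(f(0))\le\int\varphi\,d\omega_f$
for all discs $f$, and with $\int\psi\,d\nu>\int\varphi\,d\mu$. But then
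$\psi\le w\le\varphi$, contradicting \eqref{eq:jensen}. So there are discs
$f_1,\dots,f_r$, possibly repeated, for which
$\frac1r\sum_i(\delta_{f_i(0)},\omega_{f_i})$ is as close to $(\nu,\mu)$ as we
wish.

Let $J_n\in\M_n$ be the nilpotent weighted shift with weights
$$\min\big(1,\,j/\sqrt n,\,(n-j)/\sqrt n\big),\qquad 1\le j<n.$$
It is a contraction, it converges to a Haar unitary, and
$\|J_n\st J_n-J_nJ_n\st\|\le2/\sqrt n$. By Lin's theorem \cite{Lin}, a
contraction with a small self-commutator is close to a normal matrix, uniformly
in the size. So there are normal contractions $U_n$ with $\|U_n-J_n\|\to0$. The
Taylor coefficients of a disc $f$ decay exponentially, hence
$\|f(U_n)-f(J_n)\|\to0$. Also $\mu_{f(J_n)}=\delta_{f(0)}$ and
$\mu_{f(U_n)}\to\omega_f$. Taking $C=\bigoplus_if_i(J_n)$ and
$C'=\bigoplus_if_i(U_n)$ with $n$ large, we obtain what we wanted.

\begin{lemma}\label{lem:discs}
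Under the above assumptions, for every $\gamma>0$ there are a matrix $C$ and a
normal matrix $C'$ with spectrum in $\Omega$ such that $\|C-C'\|$,
$\dd(\mu_C,\nu)$ and $\dd(\mu_{C'},\mu)$ are all less than $\gamma$.
\end{lemma}

\section{The possible limits of the eigenvalue distributions}\label{sec:limits}

In this section $A_N\to x$, $\|A_N\|\le R$ and $\nu\prec\mu:=\mu_x$. We shall
perturb $A_N$ so that its eigenvalue distribution converges to $\nu$.

\subsection{Perturbations of small norm}\label{subsec:norm}
Assume first that $L_\nu=L_\mu$ off $\sigma(x)$. Fix $\epsilon\in(0,\frac12)$.
For all large $N$ we construct $B_N$ with
\begin{equation}\label{eq:goal}
\|B_N-A_N\|\le7\epsilon,\qquad\dd(\mu_{B_N},\nu)\le9\epsilon.
\end{equation}
Cover $\sigma(x)$ by open round discs $\Omega_1,\dots,\Omega_p$ with centers
$z_i\in\sigma(x)$, radii at most $\epsilon$ and $\mu$--null boundaries. Their
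union $\Omega$ is partitioned into the cells
$Q_i=\Omega_i\setminus\bigcup_{j<i}\Omega_j$.

\subsubsection{Eigenvalues near every point of the spectrum}
The analytic discs may visit cells of $\mu$--measure zero, so we first create a
supply of eigenvalues near each $z_i$.

As $\A$ is finite, $|x-z_i|$ is not invertible. As $\phi$ is faithful, there is
$c>0$ such that, for large $N$, each $A_N-z_i$ has norm at most $\epsilon/p$ on
some subspace of dimension at least $cN$. Let
$0<\eta<\min(c,\epsilon/2)/p$. Inside these subspaces choose, one after another,
mutually orthogonal subspaces of dimension $\lceil\eta N\rceil$, with
projections $P_i$. Then
$$A_N-\sum_i(A_N-z_i)P_i=\begin{bmatrix}Z&Y\\0&A'\end{bmatrix},\qquad
Z=\sum_iz_iP_i,$$
where $A'$ is a compression of $A_N$ and $\|Y\|\le R$. This changes $A_N$ by at
most $\epsilon$.

Each $\star$--moment of $A'$ differs from that of $x$ by $O(p\eta)+o(1)$. Fix
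$\eta$ so small that the remark after Lemma \ref{lem:reg} applies to $A'$. It
gives $B'$ with $\|B'-A'\|\le\epsilon$, with
$\mu_{B'}(Q_i)\ge(1-\epsilon/2)\mu(Q_i)$ for all $i$, and with the bound on the
eigenvectors. The $1/N$--neighborhood of the spectrum of $B'$ has area at most
$\pi/N$. Move each $z_i$ in $Z$ by at most $\epsilon$ to a point outside this
neighborhood, obtaining $Z'$, and put
$$\widetilde A_N=\begin{bmatrix}Z'&Y\\0&B'\end{bmatrix},\qquad
\|\widetilde A_N-A_N\|\le3\epsilon.$$

A unit eigenvector $v$ of $B'$ with eigenvalue $\lambda$ gives the eigenvector
$((\lambda-Z')^{-1}Yv,v)$ of $\widetilde A_N$, of norm at most $1+RN$. Together
with an orthonormal eigenbasis of $Z'$, these vectors yield a basis of unit
eigenvectors whose determinant has modulus at least $N^{-3N}(1+RN)^{-N}$. So
Lemma \ref{lem:normal} applies to $\widetilde A_N$.

Say that an eigenvalue has \emph{type} $i$ if it comes from $P_i$ or if it is an
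eigenvalue of $B'$ lying in $Q_i$. Eigenvalues of type $i$ are within $\epsilon$
of $z_i$, and there are at least $q_iN$ of them, where
$$q_i=(1-\epsilon)\mu(Q_i)+\eta.$$

\subsubsection{Replacing the blocks}
Apply Lemma \ref{lem:discs} with $K=\sigma(x)$. Since $\mu(\partial Q_i)=0$, we
can take $\gamma\le\epsilon$ so small that $(1-\epsilon)\mu_{C'}(Q_i)<q_i$ for
all $i$. Let $m$ be the size of $C$, let $b\ge m/\epsilon$, and put
$l=\lfloor(1-\epsilon)b/m\rfloor$. Call a $b\times b$ block of the random Schur
form of $\widetilde A_N$ \emph{good} if
\begin{itemize}
\item its strictly upper triangular part has norm at most $\epsilon$, and
\item for every $i$ it has at least $lm\,\mu_{C'}(Q_i)$ eigenvalues of type $i$.
\end{itemize}
By Chebyshev's inequality we can fix $b$ so large that, for all large $N$, each
block violates the second condition with probability at most $\epsilon$. Lemma
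\ref{lem:normal} takes care of the first condition. Hence, for large $N$, some
ordering has at least $(1-2\epsilon)N/b$ good blocks. Fix such an ordering.

In each good block we do three things. We erase the strictly upper triangular
part. We move $lm$ diagonal entries by at most $2\epsilon$, matching types with
cells, so that they form a matrix unitarily equivalent to the direct sum of $l$
copies of $C'$. Finally we replace each copy of $C'$ by $C$. The total change is
block diagonal, so its norm is at most $4\epsilon$.

The resulting matrix $B_N$ is block triangular. A fraction at least
$(1-2\epsilon)^2$ of its eigenvalues comes from copies of $C$. This gives
\eqref{eq:goal}. Letting $\epsilon$ tend to zero slowly with $N$, we get
$\|B_N-A_N\|\to0$ and $\mu_{B_N}\to\nu$.

\subsection{Enlarging the spectrum}
To remove the extra assumption we add a small normal summand. Let $u$ be the
uniform probability measure on $\D_R$. If $\|t\|\le R$ and $z$ is normal with
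distribution $u$, then $t\oplus z$ has spectrum $\D_R$. By Section
\ref{subsec:balayage}, the extra assumption then holds automatically. So Section
\ref{subsec:norm} has the following consequence.

\begin{lemma}\label{lem:pad}
Let $T_N\to t$, $\|T_N\|\le R$ and $\nu\prec\mu_t$. Let $Z_N$ be diagonal with
$\|Z_N\|\le R$ and $\mu_{Z_N}\to u$. Suppose that the relative size of $Z_N$ in
$T_N\oplus Z_N$ tends to $\theta\in(0,1)$. Then there are $B_N$ with
$\|B_N-T_N\oplus Z_N\|\to0$ and $\mu_{B_N}\to(1-\theta)\nu+\theta u$.
\end{lemma}

Now let $\nu\prec\mu_x$ be arbitrary and fix $\theta\in(0,1)$. By Lemma
\ref{lem:reg} we may assume, after increasing $R$, that $\mu_{A_N}\to\mu_x$. Put
$A_N$ in Schur form with a mixed ordering, so that its upper left corner $T_N$
of size $\lfloor(1-\theta)N\rfloor$ has $\mu_{T_N}\to\mu_x$. Every subsequence
has a further subsequence along which $T_N$ converges to some $t$. By
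\eqref{eq:necessary}, $\nu\prec\mu_x\prec\mu_t$. Along this subsequence Lemma
\ref{lem:pad} gives $B_N$ of norm at most $R+o(1)$ with
$$\|B_N-A_N\|_2\le2R\sqrt\theta+o(1),\qquad
\dd(\mu_{B_N},\nu)\le2\theta+o(1).$$
The first subsequence was arbitrary, so such $B_N$ exist along the whole
sequence. Now let $\theta$ tend to zero slowly.

It remains to see when the extra assumption is necessary. Suppose that
$\|B_N-A_N\|\to0$, that $\mu_{B_N}\to\nu$, and that $(A_N-z)^{-1}$ is bounded
for large $N$. Then the eigenvalues and the singular values of $B_N-z$ stay away
from zero. Hence $L_{\mu_{B_N}}(z)$ converges both to $L_\nu(z)$ and to
$L_{\mu_x}(z)$.

Together with \eqref{eq:necessary}, this answers our first question.

\begin{theorem}\label{thm:limits}
Let $A_N\to x$ and let $\nu$ be a compactly supported probability measure. The
following are equivalent:
\begin{enumerate}
\item $\nu\prec\mu_x$;
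\item $\mu_{B_N}\to\nu$ for some sequence $B_N\to x$;
\item $\mu_{B_N}\to\nu$ for some bounded sequence with $\|B_N-A_N\|_2\to0$.
\end{enumerate}
If in addition $L_\nu=L_{\mu_x}$ off $\sigma(x)$, one can achieve
$\|B_N-A_N\|\to0$. This additional condition is also necessary when
$\limsup_N\|(A_N-z)^{-1}\|<\infty$ for all $z\notin\sigma(x)$, in particular
when $A_N$ converges strongly.
\end{theorem}

\begin{remark}
Thus the Brown measure predicts the eigenvalues of \emph{all} matrix
approximations of $x$ if and only if $\mu_x$ is minimal for $\prec$. This
depends on $\mu_x$ alone, and not on how far $x$ is from being normal. By
Section \ref{subsec:balayage}, it holds for instance when $\supp\mu_x$ has zero
area and connected complement. In the other direction, almost every sequence of
Ginibre matrices can be given any limit $\nu$ below the circular law, including
$\delta_0$, by perturbations of vanishing norm.
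\end{remark}

\section{Large deviations and free entropy}\label{sec:ld}

\subsection{The setting}
Fix $R>0$ and $m\ge0$, and let $\cB_N=\{X\in\M_N:\|X\|\le R\}$. Let $\cL$ be the
compact metrizable space of joint $\star$--distributions of tuples
$(x,y_1,\dots,y_m)$ of operators of norm at most $R$. For $\tau\in\cL$, let
$\mu_\tau$ be the Brown measure of the first variable. A pair
$(X,Y)\in\cB_N\times\cB_N^m$ has a $\star$--distribution $\ell(X,Y)\in\cL$, and
$\mu_X$ belongs to the compact space $\cP$ of probability measures on $\D_R$.

Let $\lambda_N$ be any finite measure on $\cB_N^m$ (a constant if $m=0$).
Consider
$$\Lambda_N=dX\otimes\lambda_N\qquad\text{on }\cB_N\times\cB_N^m,$$
and assume that its total mass is at most $e^{O(N^2)}$. Averaging $\lambda_N$
over simultaneous unitary conjugations does not affect the law of
$(\ell,\mu_X)$. So we assume that $\lambda_N$ is invariant under them.

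Fix an infinite set $\cN$ of sizes and define
\begin{align*}
h(\tau)&=\inf_{\cO}\ \limsup_{N\in\cN}\ N^{-2}\log\Lambda_N(\ell\in\cO),\\
h(\tau,\nu)&=\inf_{\cO,\cU}\ \limsup_{N\in\cN}\
N^{-2}\log\Lambda_N(\ell\in\cO,\ \mu_X\in\cU),
\end{align*}
where $\cO$ and $\cU$ range over the open neighborhoods of $\tau$ and $\nu$. Our
aim is to compute the difference of these two quantities.

Let $\cT_N$ be the space of upper triangular matrices, and put
$\Van(T)=\prod_{i\ne j}|T_{ii}-T_{jj}|$. The map $(U,T)\mapsto UTU\st$, taken
modulo diagonal unitaries, has Jacobian proportional to $\Van(T)$. A generic
matrix has one preimage for each ordering of its eigenvalues
\cite[Section 6.3]{HKPV}. Hence, for every Borel set $S$ invariant under
simultaneous conjugation,
\begin{equation}\label{eq:schur}
\Lambda_N(S)=c_N\int_{\cT_N}\Van(T)\,\lambda_N\{Y:(T,Y)\in S\}\,dT.
\end{equation}
The value of $c_N$ will not matter. Restricting the integral to matrices whose
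diagonal is in a mixed order loses at most a factor $N!$.

\subsection{Surgery}\label{subsec:surgery}
Assume that $h(\tau,\nu)>-\infty$, and let $\nu'\in\cP$ satisfy
$$\text{(a)}\quad\nu'=\mu_\tau\qquad\text{or}\qquad
\text{(b)}\quad\nu'\prec\nu.$$
We shall prove that
\begin{equation}\label{eq:key}
\Sigma(\nu)>-\infty\qquad\text{and}\qquad
h(\tau,\nu')\ge h(\tau,\nu)-\Sigma(\nu)+\Sigma(\nu').
\end{equation}

Choose a subsequence of $\cN$ and neighborhoods of $(\tau,\nu)$ shrinking to
this point, in such a way that their preimages $S_N$ under $(\ell,\mu_X)$
satisfy
$$\liminf_N N^{-2}\log\Lambda_N(S_N)\ge h(\tau,\nu).$$
Fix a neighborhood of $(\tau,\nu')$ and let $S'_N$ be its preimage. Fix also a
real number $s>\Sigma(\nu)$. Truncating the logarithm from below shows that, for
large $N$, we have $\Van(T)\le e^{sN^2}$ whenever $(T,Y)\in S_N$.

\subsubsection{Freezing the diagonal blocks}
Fix $k\ge2$. Split the coordinates into consecutive groups,
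$\C^N=H_1\oplus\dots\oplus H_{k+1}$, where the first $k$ summands have dimension
$\lfloor N/(k+1)\rfloor$. Let $\cF\subset\cT_N$ consist of the matrices
supported in the blocks $(i,j)$ with $i<j\le k$. Let $\cE$ be its orthogonal
complement in $\cT_N$. The complex dimension $d$ of $\cE$ satisfies
$$d/N^2\to\theta_k=\frac{3k+1}{2(k+1)^2}.$$
The $\cE$--component of a matrix in $\cB_N$ lies in a Euclidean ball of radius
$R\sqrt N$, whose volume is at most $(\pi eR^2N/d)^d$.

Apply Fubini's theorem to \eqref{eq:schur}, restricted to diagonals which are
mixed with respect to our $k+1$ groups. We find $E_N\in\cE$ with a mixed
diagonal such that the measure $g_N$ of the set
$$\cG_N=\{(F,Y)\in\cF\times\cB_N^m:\ (E_N+F,Y)\in S_N\},$$
with respect to $dF\otimes\lambda_N$, satisfies
\begin{equation}\label{eq:upper}
\Lambda_N(S_N)\le 2\,N!\;c_N\,e^{sN^2}\Big(\frac{\pi eR^2N}{d}\Big)^dg_N.
\end{equation}
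In particular $\cG_N$ is nonempty, so the diagonal blocks $T_1,\dots,T_{k+1}$ of
$E_N$ have norm at most $R$. Pass to a subsequence along which $T_j\to t_j$. The
diagonal is mixed, so $\mu_{T_j}\to\nu$. By \eqref{eq:necessary} and
\eqref{eq:additive},
$$\nu\prec\mu_{t_j},\qquad\mu_\tau=\frac1{k+1}\sum_{j=1}^{k+1}\mu_{t_j}.$$
Put $\nu_j=\mu_{t_j}$ in case (a), and $\nu_j=\nu'$ in case (b). In both cases
$\nu_j\prec\mu_{t_j}$, and the average of the $\nu_j$ is $\nu'$.

\subsubsection{Replacing them}
We give up the last block in order to provide the normal summands required by
Lemma \ref{lem:pad}. Split $H_{k+1}=K_1\oplus\dots\oplus K_k$ into parts whose
dimensions differ by at most one. On $K_j$ choose a diagonal matrix $Z_j$ with
$\|Z_j\|\le R$ and $\mu_{Z_j}\to u$. Applied to $T_j$ and $\nu_j$, the lemma
gives matrices $B_j$ on $H_j\oplus K_j$ with $\|B_j-T_j\oplus Z_j\|\to0$. Their
sum $B=\bigoplus_{j\le k}B_j$ satisfies
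$$\mu_B\to\nu'':=\frac{\nu_1+\dots+\nu_k+u}{k+1}.$$
The total variation norm of $\nu''-\nu'$ is at most $2/k$.

Let $(F,Y)\in\cG_N$ and $X=E_N+F$. Up to an error of norm $o(1)$ which does not
depend on $F$, the matrix $B+F$ is the direct sum of the $Z_j$ and of the
compression of $X$ to $H_{k+1}^\perp$. Hence, uniformly on $\cG_N$,
\begin{equation}\label{eq:close}
\|B+F\|\le R+o(1),\qquad\|B+F-X\|_2\le2R/\sqrt k+o(1).
\end{equation}
Let $W$ be the unitary whose columns are Schur bases of $B_1,\dots,B_k$, in this
order. It does not depend on $(F,Y)$. The matrix $W\st BW$ is upper triangular,
and $W\st\cF W$ consists of strictly upper triangular matrices. Let $\cE'$ be
the orthogonal complement of $W\st\cF W$ among the strictly upper triangular
matrices. Its dimension is $d-N$.

\subsubsection{Comparing the volumes}
Let $\delta>0$ and $\rho=R/(R+3\delta)$. Consider all the pairs
\begin{equation}\label{eq:family}
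\Big(\rho\,\big(W\st(B+F)W+D+E'\big),\ W\st YW\Big),
\end{equation}
where $(F,Y)\in\cG_N$, the matrix $D$ is diagonal, $E'\in\cE'$, and
$\|D\|,\|E'\|\le\delta$. For large $N$ the first entry is upper triangular and
has norm at most $R$. After conjugation by $W$, it is within
$2R/\sqrt k+5\delta+o(1)$ of $X$ in $\|\cdot\|_2$, by \eqref{eq:close}. Its
eigenvalue distribution is within $2/k+4\delta+o(1)$ of $\nu'$. On $\cB_N$,
every $\star$--moment is Lipschitz for $\|\cdot\|_2$, uniformly in $N$. So there
are $\delta_0$ and $k_0$, depending only on $R$ and on the chosen neighborhood,
with the following property: if $\delta\le\delta_0$ and $k\ge k_0$, then all the
pairs \eqref{eq:family} lie in $S'_N$ for large $N$.

We now estimate their contribution to \eqref{eq:schur}.
\begin{itemize}
\item The variables $(F,Y)$ contribute the factor $g_N$, because $\lambda_N$ is
invariant.
\item The dilation contributes $\rho^{N(N+1)}$ to the volume and $\rho^{N(N-1)}$
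to $\Van$, hence $\rho^{2N^2}$ in total.
\item The admissible $E'$ have volume at least
$\frac12\big(\pi\delta^2/(36N)\big)^{d-N}$. Indeed, the orthogonal projection
$G'$ of a Ginibre matrix $G$ onto $\cE'$ is a conditional expectation of $G$, so
$\E\|G'\|\le3$. Thus $\|\delta G'/6\|\le\delta$ with probability at least
$\frac12$, and the density of $\delta G'/6$ is at most
$\big(36N/(\pi\delta^2)\big)^{d-N}$.
\item Let $\xi,\xi'$ be independent and uniform on $\D_\delta$. The kernel
$\E\log|z-w+\xi-\xi'|$ is continuous and is at least $\log|z-w|$. Let
$\Sigma_\delta\ge\Sigma$ be the corresponding double integral; it is finite and
continuous on $\cP$. By Jensen's inequality, the integral of $\Van(W\st BW+D)$
over $D$ is at least
$(\pi\delta^2)^N\exp\big(N^2\Sigma_\delta(\nu'')+o(N^2)\big)$.
\end{itemize}
Multiplying these factors, we get
$$\Lambda_N(S'_N)\ge c_N\,g_N\,\rho^{2N^2}\Big(\frac{\pi\delta^2}{36N}\Big)^d
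\exp\big(N^2\Sigma_\delta(\nu'')+o(N^2)\big).$$
When we compare this with \eqref{eq:upper}, the unknown factor $c_Ng_N$ cancels:
\begin{multline*}
\limsup_{N\in\cN}N^{-2}\log\Lambda_N(S'_N)\\
\ge h(\tau,\nu)-s+\Sigma_\delta(\nu'')+2\log\rho
+\theta_k\log\frac{\delta^2\theta_k}{36eR^2}.
\end{multline*}
The left side does not depend on $k$, $\delta$ or $s$. Let $k\to\infty$ with
$\delta$ and $s$ fixed. Then the last term vanishes and
$\Sigma_\delta(\nu'')\to\Sigma_\delta(\nu')$. The left side is less than
$+\infty$, so $s$ cannot be arbitrarily negative. This means that
$\Sigma(\nu)>-\infty$. Finally let $s\downarrow\Sigma(\nu)$, use
$\Sigma_\delta\ge\Sigma$, let $\delta\downarrow0$, and shrink the neighborhood
of $(\tau,\nu')$. This proves \eqref{eq:key}.

\subsection{The cost of a wrong spectrum}
Since $\cP$ is compact, a finite covering argument gives
$h(\tau)=\sup_\nu h(\tau,\nu)$. Assume that $h(\tau)>-\infty$. If
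$h(\tau,\nu)>-\infty$, then $\nu\prec\mu_\tau$ by \eqref{eq:necessary}, and case
(a) of \eqref{eq:key} gives
$$h(\tau,\nu)\le h(\tau,\mu_\tau)-\cC(\nu|\mu_\tau).$$
This inequality is trivial for all other $\nu$. As $\cC\ge0$, it follows that
$h(\tau,\mu_\tau)=h(\tau)$. We may therefore apply case (b) of \eqref{eq:key}
starting from $\mu_\tau$, and this gives the reverse inequality. If
$h(\tau)=-\infty$, then $h(\tau,\nu)=-\infty$ for every $\nu$. We have
established the basic identity.

\begin{proposition}\label{prop:main}
For every infinite set $\cN$, every $\tau\in\cL$ and every $\nu\in\cP$,
$$h(\tau,\nu)=h(\tau)-\cC(\nu|\mu_\tau).$$
\end{proposition}

\subsection{Matrix models}
Let $V$ be a continuous real function on $\cL$, and let $\lambda_N$ be arbitrary
nonzero finite measures on $\cB_N^m$. Consider the probability measures
\begin{equation}\label{eq:model}
\Prob_N=\mathcal Z_N^{-1}\,e^{-N^2V(\ell(X,Y))}\,dX\,\lambda_N(dY)
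\qquad\text{on }\cB_N\times\cB_N^m.
\end{equation}
With the norm cutoff understood, this class contains:
\begin{itemize}
\item all models of one or several complex matrices with a polynomial potential,
convex or not;
\item the matrices $A+iB$, where $A$ and $B$ are Hermitian and are coupled by an
arbitrary polynomial potential;
\item complex Gaussian matrices with a bounded mean and a positive block
variance profile (let $Y$ consist of the mean and the block projections);
\item the matrices $p(Y)+\delta G$, where $p$ is any $\star$--polynomial and $Y$
is any bounded random tuple independent of the Ginibre matrix $G$.
\end{itemize}

Apply Proposition \ref{prop:main} to $\mathcal Z_N^{-1}dX\otimes\lambda_N$,
whose mass is at most $e^{N^2\|V\|_\infty}$. The continuous weight shifts both
$h(\tau)$ and $h(\tau,\nu)$ by $-V(\tau)$. So the identity also holds when $h$
is defined with $\Prob_N$ in place of $\Lambda_N$.

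Suppose that, for a given $\tau$, the value $h(\tau)$ does not change when $\cN$
is replaced by an infinite subset. By the proposition, the same is true of
$h(\tau,\nu)$. Hence the upper limit in the definition of $h(\tau,\nu)$ may be
replaced by a lower limit. Indeed, if the lower limit for some neighborhood were
less than $h(\tau,\nu)$, a subsequence attaining it would give a smaller value
of $h(\tau,\nu)$.

This applies to all $\tau$, with $h=-I$, if $\ell$ satisfies a large deviation
principle with rate function $I$ \cite[Theorem 4.1.18]{DZ}. It applies to a
single $\tau$, with $h(\tau)=0$, if $\ell\to\tau$ in probability. On a compact
space, equality of the local upper and lower rates at every point implies a
large deviation principle \cite[Theorem 4.1.11]{DZ}. We have reached our main
result.

\begin{theorem}\label{thm:ldp}
Let $(X,Y)$ be distributed according to \eqref{eq:model}.
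\begin{enumerate}
\item Suppose that, along $\cN$, the $\star$--distribution $\ell(X,Y)$ satisfies
a large deviation principle at speed $N^2$ with rate function $I$. Then so does
the pair $(\ell(X,Y),\mu_X)$, with the good rate function
$$I(\tau)+\cC(\nu|\mu_\tau).$$
In particular $\mu_X$ satisfies a large deviation principle with rate function
$\inf_\tau\big(I(\tau)+\cC(\nu|\mu_\tau)\big)$. Its zeros are exactly the Brown
measures of the zeros of $I$.
\item Suppose only that $\ell(X,Y)\to\tau$ in probability. Then for every
$\nu\in\cP$,
$$\inf_{\cO,\cU}\ \limsup_{N\to\infty}\ N^{-2}\log
\Prob_N(\ell\in\cO,\ \mu_X\in\cU)=-\cC(\nu|\mu_\tau),$$
and the same holds with the lower limit. In particular $\mu_X\to\mu_\tau$ in
probability.
\end{enumerate}
\end{theorem}

The last assertion follows by covering the complement of a neighborhood of
$\mu_\tau$ with finitely many sets $\cU$, since $\cC(\nu|\mu_\tau)>0$ for
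$\nu\ne\mu_\tau$.

\begin{remark}
Every infinite set of sizes has an infinite subset along which the hypothesis of
(1) holds. This follows from a diagonal argument over a countable base of $\cL$
and \cite[Theorem 4.1.11]{DZ}. So the theorem describes all the subsequential
large deviations of the eigenvalues of every model \eqref{eq:model}.
\end{remark}

\subsection{Free entropy}
Let $x_1,\dots,x_r$ be operators of norm at most $R$. Up to an additive
normalization, Voiculescu's free entropy \cite{Voi} with cutoff $R$ is
$$\chi_R(x_1,\dots,x_r)=\inf_{\cO}\limsup_{N\to\infty}
\big(N^{-2}\log\vol\Gamma_N(\cO)+r\log N\big).$$
Here $\Gamma_N(\cO)\subset\cB_N^r$ is the set of microstates, that is, of tuples
whose $\star$--distribution lies in the neighborhood $\cO$ of that of
$(x_1,\dots,x_r)$. Define $\chi_R(x_1,\dots,x_r;\nu_1,\dots,\nu_r)$ in the same
way, but require also that $\mu_{X_i}\in\cU_i$, and take the infimum over the
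neighborhoods $\cU_i$ of $\nu_i\in\cP$ as well.

Fix $\cU_2,\dots,\cU_r$. Let $\lambda_N$ be $N^{rN^2}$ times Lebesgue measure on
the tuples $(X_2,\dots,X_r)\in\cB_N^{r-1}$ which satisfy these constraints.
Proposition \ref{prop:main} shows that imposing $\nu_1$ subtracts
$\cC(\nu_1|\mu_{x_1})$. Take the infimum over $\cU_2,\dots,\cU_r$ and repeat the
argument for the other variables. The costs simply add up.

\begin{theorem}\label{thm:chi}
For all $x_1,\dots,x_r$ of norm at most $R$ and all $\nu_1,\dots,\nu_r\in\cP$,
$$\chi_R(x_1,\dots,x_r;\nu_1,\dots,\nu_r)
=\chi_R(x_1,\dots,x_r)-\sum_{i=1}^r\cC(\nu_i|\mu_{x_i}).$$
\end{theorem}

\begin{remark}
Let $c$ be a circular element and let $\nu_a$ be uniform on $\D_a$, where
$0<a\le1$. Then $\nu_a\prec\mu_c=\nu_1$ and $\cC(\nu_a|\mu_c)=\log(1/a)$. So, in
the sense of Theorem \ref{thm:chi}, a fraction $a^{N^2+o(N^2)}$ of the
microstates of $c$ obeys the circular law with the wrong radius $a$.
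\end{remark}

\section{Final remarks: the scope of the formula}\label{sec:final}

We have worked with a norm cutoff throughout. We also do not prove that the
$\star$--moments satisfy a large deviation principle along all $N$. That
question is tied to the existence of the limit in the definition of free
entropy. Theorem \ref{thm:ldp} shows that passing from the $\star$--moments to
the eigenvalues adds no further obstruction.

The proof uses the fact that $X$ itself has a density of the form
\eqref{eq:model}. It covers $p(Y)+\delta G$, but not an arbitrary polynomial in
Gaussian matrices, and in that generality the formula is false. Indeed, take
$X=G^2$ and let $\nu$ be the image of $\nu_a$ under $z\mapsto z^2$, with $a<1$.
By Theorem \ref{thm:ldp} applied to $G$, the matrix $X$ can have typical
$\star$--moments and eigenvalue distribution near $\nu$ at a cost of at most
$\log(1/a)$. On the other hand, $\cC(\nu|\mu_{c^2})=2\log(1/a)$. In this example
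the polynomial is a power of another one. We do not know for exactly which
polynomials the cost is given by \eqref{eq:cost}.

\end{document}
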